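\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Hambar}{\overline{\mathrm{Ham}}}
\newcommand{\pt}{\{\mathrm{pt}\}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\title{\Large The mapping class group action on higher rank\\ character varieties is faithful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
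The moduli space of stable bundles of rank $n$ and fixed determinant of degree $d$ over a Riemann surface of genus at least $2$ carries a symplectic action of a finite extension of the mapping class group. For every coprime pair $(n,d)$, the resulting homomorphism to the symplectic mapping class group is shown to be injective. This was conjectured by Daemi and Scaduto, who proved the case of rank $2$. Faithfulness results are also obtained for the singular moduli spaces that occur when $n$ and $d$ have a common factor, including the $SU(n)$ character variety. The main step is a proof, for all $n$, that an irreducible $3$-manifold with an admissible bundle has non-zero $U(n)$ instanton homology. This was previously known for $n\leq 3$, and is here reduced to Donaldson's positivity argument for projective surfaces.
\end{abstract}

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus $g\geq 2$ and integers $n\geq 2$ and $d$. Put $\zeta=e^{2\pi i/n}$ and
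\begin{equation}\label{eq:moduli}
M=M_g^{n,d}=\{(A_i,B_i)\in SU(n)^{2g} \;:\; [A_1,B_1]\cdots[A_g,B_g]=\zeta^d\}/SU(n).
\end{equation}
This is the space of flat connections on the $PU(n)$-bundle $P\to\Sigma$ of degree $d$ mod $n$, divided by the identity component of the gauge group. The irreducible tuples form a dense open subset $M^*$, which is a symplectic manifold \cite{AB} and is identified with the moduli space of stable bundles of rank $n$ with a fixed determinant of degree $d$ \cite{NS}. When $n$ and $d$ are coprime, $M^*=M$.

Let $\widehat\Gamma=\widehat\Gamma^{n,d}_g$ be the group of isotopy classes of automorphisms of $P$ that cover orientation-preserving diffeomorphisms of $\Sigma$. There is an exact sequence
\[
1\to H^1(\Sigma;\Z/n)\to\widehat\Gamma\to\Mod(\Sigma)\to 1 .
\]
Each $\phi\in\widehat\Gamma$ pushes connections forward to give a homeomorphism $f_\phi$ of $M$ which is symplectic on $M^*$. A class $a\in H^1(\Sigma;\Z/n)$ acts by multiplying the holonomy along a loop $\gamma$ by $\zeta^{a(\gamma)}$. We obtain a homomorphism
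\[
\widehat\rho:\widehat\Gamma\to\pi_0\Symp(M^*)
\]
to the group of symplectomorphisms modulo smooth symplectic isotopy.

\begin{theorem}\label{thm:main}
If $g\geq 2$, $n\geq 2$ and $d$ is coprime to $n$, then $\widehat\rho$ is injective.
\end{theorem}

\noindent For $n=2$ the question goes back to Dostoglou and Salamon \cite{DoSa1}. It was settled in genus $2$ by Smith \cite{Smi2} and in every genus by Daemi and Scaduto \cite{DS1}, who stated Theorem \ref{thm:main} as \cite[Conjecture 4.4]{DS1}. Their recent paper \cite{DS2} gives a second proof in rank $2$ and extends the result to $SU(2)$ moduli spaces of punctured surfaces. We know of no earlier case with $n\geq 3$.

Our methods do not need coprimality. When $n$ divides $d$, the space $M$ is the $SU(n)$ character variety and $\Mod(\Sigma)$ is naturally a subgroup of $\widehat\Gamma$. A faithfulness problem for the $SU(2)$ character variety was proposed by Lipshitz; see \cite[\S 4]{DS1}. Call $(g,n,d)$ \emph{exceptional} if $g=n=2$ and $d$ is even. In that case the hyperelliptic involution acts on $M$ as the identity \cite{Rub}.

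Since $M$ may be singular, there is a choice of which isotopies to allow, and we treat two possibilities. A \emph{smooth function} on $M$ is one induced by a smooth conjugation-invariant function on $SU(n)^{2g}$. Its Hamiltonian flow on $M^*$ extends continuously to $M$; see Section \ref{sec:proofs}. Write $\Hambar(M)$ for the set of homeomorphisms of $M$ that are uniform limits of finite compositions of such flows. In the coprime case it contains all Hamiltonian diffeomorphisms.

\begin{theorem}\label{thm:ham}
Let $g\geq2$, $n\geq 2$ and $d$ be arbitrary. Then $f_\phi\in\Hambar(M)$ if and only if either $\phi=1$, or $(g,n,d)$ is exceptional and $\phi$ is the hyperelliptic involution.
\end{theorem}

The second possibility is to allow all symplectic isotopies of the open manifold $M^*$, with no condition near the singular set. This is the relation used to define $\widehat\rho$.

\begin{theorem}\label{thm:open}
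Let $n\geq 2$ and $d$ be arbitrary. If $g\geq 3$, then $\widehat\rho$ is injective. If $g=2$, the image of $\ker\widehat\rho$ in $\Mod(\Sigma)$ is generated by the hyperelliptic involution in the exceptional case, and is trivial otherwise. In particular, for the $SU(n)$ character variety, $\Mod(\Sigma)\to\pi_0\Symp(M^*)$ is injective unless $g=n=2$.
\end{theorem}

\noindent Theorem \ref{thm:open} leaves one point undecided: whether $\ker\widehat\rho$ can meet the finite group $H^1(\Sigma;\Z/n)$ non-trivially when $g=2$ and $\gcd(n,d)>1$.

As in \cite{DS1}, which draws on Clarkson's work \cite{Cla}, a mapping class is detected by the instanton homology of a $3$-manifold built from it. Two inputs for higher rank are identified in \cite{DS1}: a non-vanishing theorem and an Atiyah--Floer isomorphism. We prove the first and avoid the second.

\begin{theorem}\label{thm:nonvanishing}
Let $Y$ be a closed oriented irreducible $3$-manifold, and let $w$ be a $1$-cycle whose intersection number with some closed oriented surface in $Y$ is coprime to $n$. Then the $U(n)$ instanton homology $I^n(Y,w)$ with complex coefficients is non-zero.
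\end{theorem}

\noindent This is due to Kronheimer and Mrowka for $n=2$ \cite{KM1,KM3}, and to Daemi, Iida and Scaduto for $n=3$ \cite{DIS}. Those proofs depend either on cases of Witten's conjecture or on eigenvalue computations in the instanton homology of a circle times a surface. Ours uses neither. We begin as in \cite{KM1} by embedding $Y$ in a symplectic $4$-manifold, which after blowing up is a Lefschetz fibration. We then embed the complement of a fiber in a projective surface, in such a way that the determinant line bundle becomes algebraic. There Donaldson's positivity argument applies \cite{Don2,DX}. The idea that Lefschetz fibrations become holomorphic after stabilization comes from Auroux's work \cite{Aur}; we give a direct construction which keeps track of the line bundle.

In place of an Atiyah--Floer isomorphism we realize Hamiltonian flows by holonomy perturbations. In rank $2$ this is the approach of \cite{DS2}, with antecedents in \cite{KM2,Zen}. By using perturbations that involve several based loops at once, as in \cite{DoSa2}, we can realize the flow of any smooth function exactly and in any rank.

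Section \ref{sec:background} collects what is needed from gauge theory. Theorem \ref{thm:nonvanishing} is proved in Section \ref{sec:nonvanishing}, and Theorems \ref{thm:main}--\ref{thm:open} in Section \ref{sec:proofs}. Section \ref{sec:further} lists some remaining problems.

\section{Background on higher rank instanton homology}\label{sec:background}

Manifolds of dimension $3$ and $4$ are connected and oriented, Floer groups have complex coefficients, and we use the same symbol for a cycle, its homology class and the Poincar\'e dual class.

Let $Y$ be a closed $3$-manifold and $w$ a $1$-cycle, that is, an oriented link with integer multiplicities. Let $L_w$ be the dual line bundle, with a connection that is trivial outside a thin neighborhood of $w$. We consider unitary connections on $L_w\oplus\C^{n-1}$ inducing this connection on the determinant, modulo gauge transformations of determinant $1$. Such a connection is called \emph{flat} if the trace-free part of its curvature vanishes. Away from $w$ it is then a flat $SU(n)$-connection, with holonomy $\zeta^k$ around a suitably oriented meridian of a component of multiplicity $k$.

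The pair $(Y,w)$ is \emph{admissible} if the intersection number of $w$ with some closed oriented surface is coprime to $n$. For such pairs Kronheimer and Mrowka \cite{KM4} defined $I^n(Y,w)$; see also \cite[\S 3.1]{DX}. It is functorial for cobordisms of admissible pairs, and up to isomorphism depends only on $Y$ and the class of $w$ modulo $n$. It is the homology of a finite-dimensional complex $C(Y,w)$ generated by the critical points of a perturbed Chern--Simons functional $CS+f$.

The perturbations are built from \emph{cylinder functions} \cite[\S 3.2]{KM4}. Take immersions $q_1,\dots,q_l$ of $S^1\times D^2$ into $Y$ that agree near $\{1\}\times D^2$; ours will avoid the neighborhood of $w$. Take also a smooth conjugation-invariant function $h:SU(n)^l\to\R$, and a non-negative $2$-form $\nu$ of integral $1$ supported in the interior of $D^2$. The associated cylinder function is
\[
A\mapsto\int_{x\in D^2}h(\Hol_x(A))\,\nu ,
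\]
where $\Hol_x(A)$ is the tuple of holonomies along the loops $q_i(\cdot,x)$.

For a $4$-manifold or surface $X$, put
\[
\bA(X)=\bigotimes_{r=2}^n \mathrm{Sym}^*\big(H_0(X;\C)\oplus H_2(X;\C)\big)\otimes\Lambda^*H_1(X;\C),
\]
and write $\alpha_{(r)}$ for a homology class $\alpha$ placed in the factor indexed by $r$. Up to sign, it stands for the slant product with $\alpha$ of the $r$th Chern class of the universal bundle. A closed $4$-manifold with $b^+(X)\geq2$ and a $2$-cycle $w$ has a Donaldson invariant $D_{X,w}:\bA(X)\to\C$ of rank $n$; see \cite{Kro} and \cite[\S 2.1]{DX}. In all our applications $w$ has intersection number coprime to $n$ with some class. Overall signs play no role.

We use the following three facts.

\begin{itemize}
\item[(F1)] If $f$ is a finite sum of cylinder functions and $CS+f$ has no critical points, then $I^n(Y,w)=0$.
\end{itemize}

\noindent Here $f$ need not be small. Smallness enters the construction only to keep the critical points irreducible, and the usual continuation argument factors the identity map of $I^n(Y,w)$ through the complex of $CS+f$, which is zero. Large perturbations are used in the same way in \cite{KM2,DS2}.

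The second fact is the Fukaya--Floer gluing theory, developed for all $n$ by Daemi and Xie \cite[\S 3.3, \S 6.3]{DX}. For $j\geq0$ let
\[
R=\C[s_{r,i}\;:\;2\leq r\leq n,\ 1\leq i\leq j]/(s_{r,i}^2),\qquad t_r=s_{r,1}+\dots+s_{r,j}.
\]
This is a local ring with nilpotent maximal ideal $\mathfrak m$, in which the monomials $\prod t_r^{e_r}$ with all $e_r\leq j$ are linearly independent.

\begin{itemize}
\item[(F2)] Let $(Y,w)$ be admissible and let $\ell_2,\dots,\ell_n$ be $1$-cycles in $Y$. There is an $R$-linear differential on $\mathbf C=C(Y,w)\otimes R$ which reduces modulo $\mathfrak m$ to the Floer differential. A compact $4$-manifold $X_1$ with boundary $Y$, together with $2$-chains $w_1$ and $\Gamma_1^r$ bounding $w$ and $\ell_r$ and an element $z_1\in\bA(X_1)$, determines a cycle $x\in\mathbf C$. Similar data on a manifold $X_2$ with boundary $-Y$ determine an $R$-linear chain map $\xi:\mathbf C\to R$. Modulo $\mathfrak m$, these are the ordinary relative invariants of $(X_i,w_i,z_i)$. If $X=X_1\cup_YX_2$ has $b^+\geq2$ and $\Gamma^r=\Gamma_1^r\cup\Gamma_2^r$, then
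\begin{equation}\label{eq:gluing}
\xi(x)=D_{X,w_1\cup w_2}\Big(z_1z_2\exp\sum_r t_r\Gamma^r_{(r)}\Big).
\end{equation}

\item[(F3)] Let $F$ be a closed surface of positive genus. The relative invariants of $D^2\times F$, with the $2$-cycles $D^2\times\pt+lF$ for $l\in\Z$ and with insertions $z\in\bA(F)$, span the dual of $I^n(S^1\times F,S^1\times\pt)$.
\end{itemize}

\noindent For (F3) in arbitrary rank, see \cite[\S 3.2]{DX} and the summary in \cite[\S 2]{DIS}. Part (ii) of the next lemma is a qualitative version of Mu\~noz's approach to fiber sums \cite{Mun}.

\begin{lemma}\label{lemma:gluing}
Let $X=X_1\cup_YX_2$ be closed with $b^+(X)\geq2$, and let $w=w_1\cup w_2$ be a $2$-cycle for which $(Y,w\cap Y)$ is admissible.
\begin{itemize}
\item[(i)] If $D_{X,w}\neq0$, then $I^n(Y,w\cap Y)\neq0$.
\item[(ii)] Suppose that $(Y,w\cap Y)=(S^1\times F,S^1\times\pt)$ with $F$ of positive genus, and that $D_{X,w}(w_{(2)}^e z)\neq0$ for some $e\geq0$ and $z\in\bA(X_2)$. Put $X'=X_1\cup (D^2\times F)$ and $w'=w_1\cup (D^2\times\pt)$. If $b^+(X')\geq2$, then $D_{X',w'+lF}\neq0$ for some $l\in\Z$.
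\end{itemize}
\end{lemma}

\begin{proof}
A complex of free $R$-modules whose reduction modulo $\mathfrak m$ is acyclic is itself acyclic, as one sees from the finite filtration by powers of $\mathfrak m$.

For (i), suppose that $I^n(Y,w\cap Y)=0$. Then $\mathbf C$ is acyclic for every $j$ and all $\ell_r$, so \eqref{eq:gluing} is always zero. Thus $D_{X,w}$ vanishes on all elements $z_1z_2\prod_r(\Gamma^r_{(r)})^{e_r}$ with $\Gamma^r\in H_2(X;\Z)$. These span $\bA(X)$, because powers of integral classes span $\mathrm{Sym}^*H_2(X;\C)$, while $H_0(X)$ and $H_1(X)$ are generated by classes from $X_1$ and $X_2$.

For (ii), take $j\geq e$, $\ell_2=S^1\times\pt$ and $\ell_r=0$ for $r>2$. Let $x$ be the cycle defined by $(X_1,w_1)$ with $\Gamma_1^2=w_1$, the other $\Gamma_1^r$ zero, and $z_1=1$. By the hypothesis and \eqref{eq:gluing}, $x$ is not a boundary. Use (F3) to choose pairs $(l_\alpha,z_\alpha)$, $1\leq\alpha\leq m$, whose relative invariants form a basis of the dual of $I^n(Y,w\cap Y)$. With $\Gamma_2^2=D^2\times\pt$ they define a chain map
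\[
(\xi_1,\dots,\xi_m):\mathbf C\to R^m ,
\]
where $R^m$ has zero differential. Its mapping cone is acyclic modulo $\mathfrak m$, hence acyclic. So $\xi_\alpha(x)\neq0$ for some $\alpha$, and \eqref{eq:gluing} gives $D_{X',w'+l_\alpha F}\neq0$.
\end{proof}

\begin{lemma}\label{lemma:sum}
If $I^n(Y,w)\neq0$, then $I^n(Y\#(S^1\times S^2),w)\neq0$.
\end{lemma}

\begin{proof}
Write $[0,1]\times Y$ as a $1$-handle followed by a cancelling $2$-handle, both away from $[0,1]\times w$. By functoriality, the identity map of the first group factors through the second.
\end{proof}

\section{Non-vanishing in every rank}\label{sec:nonvanishing}

The starting point is Donaldson's non-vanishing theorem for projective surfaces \cite{Don2}, \cite[Ch.~10]{DK}, a higher rank version of which appears in \cite[\S 2]{DX}. We include the argument in order to make clear that $b_1$ is allowed to be non-zero.

\begin{prop}\label{prop:projective}
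Let $S$ be a smooth complex projective surface with $b^+(S)\geq2$. Let $w$ be a divisor and $H$ an ample divisor with $w\cdot H$ coprime to $n$. Then $D_{S,w}(H_{(2)}^k)\neq0$ for some $k$.
\end{prop}

\begin{proof}
Choose a K\"ahler metric in the class $H$. Let $\cM_c$ be the quasi-projective moduli space of slope-stable bundles of rank $n$ with determinant $\mathcal O(w)$ and $c_2=c$. Coprimality rules out reducible instantons, so $\cM_c$ is the instanton moduli space \cite{Don1}. A point $E$ is regular exactly when $H^2(\mathrm{End}_0E)=0$, and the expected complex dimension is
\[
k(c)=2nc-(n-1)w^2-(n^2-1)\chi(\mathcal O_S).
\]
The space $\cM_c$ is empty for $c\ll0$ and non-empty for arbitrarily large $c$ \cite[Ch.~5]{HL}. By Gieseker--Li \cite{GL} and O'Grady \cite{OG}, there is a $c_0$ such that the regular points are dense in $\cM_c$ for all $c\geq c_0$; see \cite[Ch.~9]{HL}. Only finitely many $\cM_c$ with $c<c_0$ are non-empty, so their dimensions exceed $k(c)$ by at most a constant $b$.

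Fix $c\geq c_0$ with $\cM_c\neq\emptyset$, $k:=k(c)>0$ and $(2n-2)(c-c_0)\geq b$. If $l\geq1$ and $\cM_{c-l}$ is non-empty, then
\begin{equation}\label{eq:dimension}
\dim\cM_{c-l}<k-2l .
\end{equation}
Indeed, the dimension is $k-2nl$ if $l\leq c-c_0$, and is at most $k-2nl+b$ otherwise.

Take $m$ large and coprime to $n$, and choose smooth curves $C_1,\dots,C_k\in|mH|$ with no triple intersections. By Bogomolov's restriction theorem \cite[Thm.~7.3.5]{HL}, every bundle in $\bigcup_{c'\leq c}\cM_{c'}$ is stable on each $C_i$. This gives morphisms $r_i:\cM_{c'}\to N_i$, where $N_i$ is the moduli space of stable bundles on $C_i$ with the restricted determinant. The degree $mH\cdot w$ is coprime to $n$, so $N_i$ is smooth and projective, with ample anticanonical bundle \cite{Ram}. For $m$ large each $r_i$ is injective on $\cM_c$. To see this, note that boundedness, Serre duality and Serre vanishing give $H^1(E^*\otimes E'(-mH))=0$ for all $E,E'\in\cM_c$. An isomorphism over $C_i$ therefore extends to a non-zero map $E\to E'$, which is an isomorphism by stability.

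Embed $N_i$ in projective space by a power of its anticanonical bundle. Choose general hyperplanes one after another, and let $V_i$ denote the preimage of the $i$th under $r_i$. By Bertini's theorem and \eqref{eq:dimension}:
\begin{itemize}
\item[(a)] $\cM_c\cap V_1\cap\dots\cap V_k$ is a finite transverse intersection consisting of regular points;
\item[(b)] for $l\geq1$, no point of $\cM_{c-l}$ lies in $k-2l$ or more of the $V_i$.
\end{itemize}
The set in (a) is non-empty. This follows by induction from the injectivity of the $r_i$, since a general hyperplane meets any given constructible set of positive dimension.

It remains to identify the number of these points with a Donaldson invariant. Choose neighborhoods $\nu_i$ of the $C_i$ as in the definition of the invariant \cite{Kro}, with no triple intersections. Over the space of gauge equivalence classes of irreducible connections on $\nu_i$ there is the determinant line bundle of the $\bar\partial$-operator on $C_i$ coupled to $\mathrm{End}_0E$. By the families index theorem, its first Chern class is a non-zero multiple of the class associated to $(C_i)_{(2)}$. Over the open set of connections that are stable on $C_i$, this line bundle or its dual is the pullback of the anticanonical bundle of $N_i$. Our hyperplane thus defines a section of a power of the line bundle over that open set. Multiply it by a positive function which decays fast enough that the product extends by zero.

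Cut down the instanton moduli space by these $k$ sections. Suppose a sequence in the cut-down space has an Uhlenbeck limit in $\cM_{c-l}$ with $l\geq1$. There are at most $l$ bubble points, and they meet at most $2l$ of the $\nu_i$. The limiting bundle is stable on every $C_i$, so it lies in $V_i$ for each of the remaining indices. This contradicts (b). The same argument applies to a sequence of solutions for perturbations of the metric, the equation and the sections that tend to zero. Hence, for small generic perturbations, the cut-down space is confined to a small neighborhood of the transverse intersection (a), and has the same signed count. The orientation of the moduli space agrees with the complex orientation up to one overall sign, so the points in (a) all count with the same sign. Their number is therefore a non-zero multiple of $D_{S,w}(H_{(2)}^k)$.
\end{proof}

Below, a Lefschetz fibration has closed connected fibers and positively oriented critical points, with at most one critical point in each fiber.

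\begin{prop}\label{prop:embedding}
Let $W\to D^2$ be a Lefschetz fibration whose fiber $F$ has genus at least $3$ and whose vanishing cycles are non-separating. Let $w\in H^2(W;\Z)$ satisfy $w\cdot F=1$. Then there are a smooth projective surface $S$, a morphism $\pi:S\to B$ onto a smooth curve, a holomorphic section $\sigma$, and a closed disk $D\subset B$, such that $\pi^{-1}(D)\to D$ is isomorphic to $W$ as an oriented Lefschetz fibration, by an isomorphism under which the class of $\sigma$ restricts to $w$.
\end{prop}

\begin{proof}
We first represent $w$ by a smooth section. Choose $q\in F$ away from the vanishing cycles $\gamma_1,\dots,\gamma_r$. Regarded as curves in $F\setminus q$, they determine a section $s$ of $W$ through $q$ which misses the thimbles $e_1,\dots,e_r$. Since $W$ retracts onto $F\cup e_1\cup\dots\cup e_r$ and $w-s$ vanishes on $F$, we can write $w-s=\sum m_ie_i^*$, where $e_i^*$ is the class of the cochain dual to $e_i$. Isotoping $\gamma_i$ in $F$ does not change $W$, but it changes $e_i$ by the track of the isotopy. If this track crosses $q$ algebraically $m$ times, the class of the associated section changes by $\pm m e_i^*$. As $\gamma_i$ is non-separating, every $m$ occurs: use an ambient isotopy whose inverse drags $q$ around a loop having intersection number $\pm m$ with $\gamma_i$. So we may assume that $w=s$.

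Next we construct one holomorphic fibration with full monodromy. In the moduli space of stable one-pointed curves of the genus of $F$, let $U$ be the set of irreducible pointed curves with at most one node and no non-trivial automorphisms. This is a smooth connected quasi-projective variety carrying a universal family, and the nodal curves form a non-empty smooth divisor $\Delta\subset U$. The preimage of $U\setminus\Delta$ in Teichm\"uller space is the complement of a proper analytic subset, so it is connected. Hence the monodromy $\pi_1(U\setminus\Delta)\to\Mod(F,q)$ is onto.

Cut $U$ by general hyperplanes down to a smooth connected curve $B^\circ$. It meets $\Delta$ transversely in at least one point $b_*$, and $\pi_1(B^\circ\setminus\Delta)\to\pi_1(U\setminus\Delta)$ is onto by the Bertini theorem for fundamental groups \cite[Thm.~1.1]{FL}. The universal family over $B^\circ$ has smooth total space and a Lefschetz critical point over $b_*$. After compactifying and resolving singularities we obtain a morphism $\pi_0:S_0\to B_0$ of smooth projective varieties. The marked points extend to a section.

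Identify a regular pointed fiber, over $b_0\in B^\circ$, with $(F,q)$. The group $\Mod(F,q)$ acts transitively on non-separating curves in $F\setminus q$. So for each $i$ there is a path from $b_0$ to $b_*$, otherwise avoiding the critical values, whose vanishing cycle in $F\setminus q$ is $\gamma_i$. Make these paths immersed, leaving $b_0$ in distinct directions in the correct cyclic order. They define an immersion of a planar star with $r$ edges. This extends to an orientation-preserving immersion $u:D\to B_0$ of a thin disk neighborhood of the star, under which only the $r$ tips map to critical values. By construction $u^*S_0$, with its section, is isomorphic to $(W,s)$.

Finally we extend $u$ to a branched covering. Enlarge $D$ slightly to a disk $D'$ for which $u(\partial D')$ is in general position. Triangulate $B_0$ so that $u(\partial D')$ lies in the $1$-skeleton and no vertex is a critical value of $\pi_0$. Then $D'$ is a union of copies of triangles of $B_0$. Add disjoint triangles until every triangle of $B_0$ has the same number of copies. For each edge of $B_0$, the gluings present in $D'$ give a partial bijection between the copies of the two adjacent triangles. Extend it to a bijection and glue accordingly. The result is a closed surface which contains the interior of $D'$ and covers $B_0$ with branching only over vertices.

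Let $B$ be the component containing $D$, with the complex structure pulled back from $B_0$, and put $S=S_0\times_{B_0}B$. No branch value is a critical value of $\pi_0$, so $S$ is smooth. It is finite over $S_0$, so it is projective. Take $\sigma$ to be the pullback of the section of $\pi_0$.
\end{proof}

\begin{prop}\label{prop:lefschetz}
Let $X\to S^2$ be a Lefschetz fibration with $b^+(X)\geq2$, whose fiber $F$ has genus at least $3$ and whose vanishing cycles are non-separating. If $w\in H^2(X;\Z)$ and $w\cdot F=1$, then $D_{X,w+lF}\neq0$ for some $l\in\Z$.
\end{prop}

\begin{proof}
Write $X=W\cup(D^2\times F)$, and use Proposition \ref{prop:embedding} to embed $W$ in $S$. The image of $H_2(W;\R)$ in $H_2(X;\R)$ is the hyperplane orthogonal to $F$, so $W$ contains a class of positive square. In $S$ this class is orthogonal to $F$, which is non-zero and has square zero. This forces $b^+(S)\geq2$.

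We need a polarization that crosses $\partial W$ only along $\sigma$. Let $H_0$ be any ample divisor and put $a=H_0\cdot F$. By Zariski's lemma \cite[III.8]{BHPV}, the radical of the intersection form on the components of a fiber is spanned by the fiber itself. Since $(H_0-a\sigma)\cdot F=0$, there is a $\Q$-divisor $V_0$, supported on the reducible fibers, such that
\[
(a\sigma+V_0)\cdot C=H_0\cdot C>0
\]
for every component $C$ of every fiber. Thus $a\sigma+V_0$ is relatively ample. Choose $m>0$ with $mV_0$ integral. Then $H=m(a\sigma+V_0)+bF$ is ample for all large $b$, and as $\sigma\cdot F=1$ we may choose $b$ so that $H\cdot\sigma$ is coprime to $n$. The fibers in $W$ are irreducible, so $H=ma\sigma+V$ with $V$ supported outside $W$.

Proposition \ref{prop:projective} gives $D_{S,\sigma}(H_{(2)}^k)\neq0$ for some $k$, and therefore
\[
D_{S,\sigma}\big(\sigma_{(2)}^eV_{(2)}^{k-e}\big)\neq0
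\]
for some $e$. Identify $\partial W$ with $S^1\times F$ using $X$. The class of $\sigma$ agrees with $w$ on $W$, so it can be represented by a surface meeting $\partial W$ in $S^1\times\pt$. Lemma \ref{lemma:gluing}(ii), with $X_1=W$, now yields a class $w'\in H^2(X;\Z)$ with $w'|_W=w|_W$ and $D_{X,w'}\neq0$. The kernel of $H^2(X;\Z)\to H^2(W;\Z)$ is generated by $F$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
Admissibility implies $b_1(Y)>0$, and irreducibility excludes $S^1\times S^2$. By Gabai \cite{Gab}, $Y$ has an oriented taut foliation. By \cite[Prop.~15]{KM1}, $Y$ then embeds as a separating hypersurface in a closed symplectic $4$-manifold $(X_0,\Omega)$, such that both sides have $b^+>0$ and $H^2(X_0;\Z)\to H^2(Y;\Z)$ is onto. (For the approximation of foliations of low regularity by contact structures, on which this rests, see \cite{Bow,KR}.) In particular $b^+(X_0)\geq2$.

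After perturbing and rescaling, we may assume that $[\Omega]$ is integral. For all large $k$ there is a Lefschetz pencil on $X_0$ with fibers dual to $k[\Omega]$ \cite{Don3}. After doubling $k$, all its fibers may be taken irreducible; see \cite[\S 3]{Smi1} and \cite[Prop.~2.4]{DoSm}. Choose $k$ divisible by $n$, and so large that the fibers have genus at least $3$. Move $Y$ off the base points and blow them up. We obtain a Lefschetz fibration $X\to S^2$ as in Proposition \ref{prop:lefschetz}, which contains $Y$, and whose fiber class $F$ restricts to a class divisible by $n$ on $Y$.

Extend $w$ to a class $\widetilde w\in H^2(X;\Z)$. An exceptional sphere misses $Y$ and meets $F$ once, so after adding a multiple of it we have $\widetilde w\cdot F=1$. By Proposition \ref{prop:lefschetz}, $D_{X,\widetilde w+lF}\neq0$ for some $l$. The restriction of $\widetilde w+lF$ to $Y$ is congruent to $w$ modulo $n$, so Lemma \ref{lemma:gluing}(i) gives $I^n(Y,w)\neq0$.
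\end{proof}

We record a consequence, which was proved for $n=2$ in \cite{KM3} and for $n=3$ in \cite{DIS}.

\begin{corollary}
A $PU(n)$-bundle over a closed oriented $3$-manifold $Y$ has a flat connection if and only if it is trivial on every embedded $2$-sphere.
\end{corollary}

\begin{proof}
The condition is clearly necessary. For the converse, the prime decomposition reduces us to irreducible $Y$. The bundle is classified by the reduction modulo $n$ of some $w\in H^2(Y;\Z)$. Let $m$ be the greatest common divisor of $n$ and the values of $w$ on $H_2(Y;\Z)$, and write $w=mu+\tau$ with $\tau$ torsion. There are projectively flat unitary bundles $E$ and $E'$ of rank $n/m$ with first Chern classes $u$ and $u+\tau$. This is trivial if $m=n$, and follows from Theorem \ref{thm:nonvanishing} and (F1) otherwise. Their central curvatures can be chosen equal. Then $E^{\oplus(m-1)}\oplus E'$ is projectively flat, with first Chern class $w$.
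\end{proof}

\section{Proofs of the faithfulness theorems}\label{sec:proofs}

Fix $p\in\Sigma$, and view $M$ as the space of flat connections, in the sense of Section \ref{sec:background}, associated to the $0$-cycle $dp$. The matrices $A_i,B_i$ in \eqref{eq:moduli} are the holonomies along standard generators $\alpha_i,\beta_i$ of $\pi_1(\Sigma\setminus p)$.

We begin by lifting Hamiltonian flows to the space of connections. Choose immersions $q_1,\dots,q_{2g}$ of $S^1\times[-1,1]$ into $\Sigma$ which avoid a neighborhood of $p$, agree near $\{1\}\times[-1,1]$, and have the standard generators as their cores. Let $\chi$ be a non-negative bump function on $(-1,1)$ with integral $1$. Given a smooth invariant function $h$ on $SU(n)^{2g}$ and a connection $a$ on $\Sigma$, put
\[
\widetilde h(a)=\int_{-1}^1h(\Hol_s(a))\,\chi(s)\,ds ,
\]
where $\Hol_s(a)$ is the tuple of holonomies along the loops $q_i(\cdot,s)$. For flat $a$ the conjugacy class of this tuple is independent of $s$, so that $\widetilde h(a)=h([a])$.

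Let $X_h$ be the Hamiltonian vector field of $\widetilde h$ for the Atiyah--Bott form. The $1$-form $X_h(a)$ is a sum of push-forwards, under the $q_i$, of $\chi(s)ds$ times parallel transports of the partial derivatives of $h$. The jumps along $\{1\}\times[-1,1]$ cancel because $h$ is invariant. It follows that $X_h$ is bounded and Lipschitz in the $C^0$ norm and locally Lipschitz in each $C^k$ norm. Moreover $\|X_h(a)\|_{C^k}\leq C(1+\|a\|_{C^k})$, where $C$ depends only on $h$, $k$ and a bound for $\|a\|_{C^{k-1}}$. So $X_h$ generates a complete gauge-equivariant flow on smooth connections. Gauge invariance of $\widetilde h$ gives $d_aX_h(a)=0$, and so the flow preserves flatness. It descends to a continuous flow on $M$ which preserves $M^*$ and is there the Hamiltonian flow of $h$. This is the extension used to define $\Hambar(M)$.

Every compactly supported smooth function on $M^*$ is induced by a smooth invariant function on $SU(n)^{2g}$, as one sees by extending and averaging. Approximating a time-dependent Hamiltonian by ones that are piecewise constant in time, we find that $\Hambar(M)$ contains all compactly supported Hamiltonian diffeomorphisms of $M^*$, extended by the identity.

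Call a pair $(K_-,K_+)$ of closed subsets of $M$ \emph{non-displaceable} if $\psi(K_-)\cap K_+\neq\emptyset$ for all $\psi\in\Hambar(M)$.

\begin{lemma}\label{lemma:perturbation}
Let $(Y,w)$ be an admissible pair containing a copy of $[-1,1]\times\Sigma$ which meets $w$ in $[-1,1]\times\{p\}$ with multiplicity $d$. Let $K_\pm\subset M$ be closed sets such that every flat connection on the complement of $(-1,1)\times\Sigma$ restricts on $\{\pm1\}\times\Sigma$ to a point of $K_\pm$. If $I^n(Y,w)\neq0$, then $(K_-,K_+)$ is non-displaceable.
\end{lemma}

\begin{proof}
Since $K_\pm$ are compact, it is enough to consider $\psi=\psi_m\circ\dots\circ\psi_1$, where $\psi_j$ is the time-one flow of a smooth function $h_j$. Choose non-negative bump functions $\chi_1,\dots,\chi_m$ of integral $1$, supported in successive disjoint subintervals of $(-1,1)$. For a connection $A$ on $Y$, let $a(t)$ be its restriction to $\{t\}\times\Sigma$, and put
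\[
f(A)=\kappa\sum_j\int_{-1}^1\chi_j(t)\,\widetilde h_j(a(t))\,dt .
\]
This is a sum of cylinder functions, for the immersions $(\theta,s,t)\mapsto(t,q_i(\theta,s))$ and the $2$-forms $\chi(s)\chi_j(t)\,ds\wedge dt$. The non-zero constant $\kappa$ depends only on the normalizations of $CS$ and of the symplectic form and on the orientation of $Y$, and is fixed below.

By (F1), $CS+f$ has a critical point $A$, which we may take to be smooth. It is flat outside $(-1,1)\times\Sigma$, so $[a(\pm1)]\in K_\pm$. The function $f$ does not involve the $dt$-component of $A$, and varying that component shows that every $a(t)$ is flat. Put $A$ in temporal gauge on $[-1,1]\times\Sigma$. For the appropriate $\kappa$, the remaining critical point equation is
\[
\dot a(t)=\sum_j\chi_j(t)X_{h_j}(a(t)).
\]
Therefore $[a(1)]=\psi([a(-1)])$, and this point lies in $\psi(K_-)\cap K_+$.
\end{proof}

Let $T\subset\Sigma\setminus p$ be an embedded one-holed torus. For $k\in\Z$ define the closed set
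\[
K(T,k)=\{[a]\in M\;:\;\text{the holonomy of $a$ around $\partial T$ is }\zeta^k\}.
\]
This holonomy is the commutator of the holonomies along two generators of $\pi_1(T)$, and a commutator in $SU(n)$ depends only on the images of its entries in $PU(n)$. So $K(T,k)$ is defined by a condition on the associated representation $\pi_1(\Sigma)\to PU(n)$. Consequently it depends only on the isotopy class of $T$ in the closed surface, and
\begin{equation}\label{eq:equivariance}
f_\phi(K(T,k))=K(\phi(T),k)
\end{equation}
for $\phi\in\widehat\Gamma$. If $k$ is coprime to $n$, then $K(T,k)\subset M^*$. Indeed, taking the determinant of the commutator on an invariant subspace of dimension $r$ gives $\zeta^{kr}=1$. Write $i(\cdot,\cdot)$ for the geometric intersection number in $\Sigma$.

\begin{prop}\label{prop:tori}
Let $T_\pm$ be one-holed tori in $\Sigma$ with $i(\partial T_-,\partial T_+)>0$. Let $k_\pm$ be integers, with $k_-$ coprime to $n$. Then the pair $(K(T_-,k_-),K(T_+,k_+))$ is non-displaceable.
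\end{prop}

\begin{proof}
Isotope $T_\pm$ off $p$. Form $Z$ by attaching $2$-handles to $[-2,2]\times\Sigma$ along $\{\pm2\}\times\partial T_\pm$, and let $Y$ be the double of $Z$ along its whole boundary.

We claim that $Y$ is irreducible. The surface $\{0\}\times\Sigma$ splits $Z$ into compression bodies $C_\pm$. Each is a boundary connected sum of two thickened closed surfaces of positive genus, along a disk with boundary $\partial T_\pm$. An outermost arc argument shows that this is the only essential disk in $C_\pm$ up to isotopy. Suppose that $Z$ contains an essential sphere or a compressing disk for its boundary. By Casson and Gordon's form of Haken's lemma \cite[Lemma 1.1]{CG}, there is one which meets $\{0\}\times\Sigma$ in a single essential circle and misses an essential disk of each of $C_\pm$. This circle bounds a disk on at least one side. It is thus isotopic to one of the curves $\partial T_\pm$ and can be made disjoint from the other, contrary to hypothesis. So $Z$ is irreducible with incompressible boundary, and its double is irreducible.

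Let $c_\pm$ be the cocore arcs of the $2$-handles, and let $w\subset Y$ be the double of the relative cycle
\[
d\,([-2,2]\times\{p\})+k_-c_-+k_+c_+ .
\]
The curves $\partial T_\pm$ are meridians of $c_\pm$. We orient the arcs so that a flat connection has holonomy $\zeta^{k_\pm}$ around these curves. Then flat connections on the complement of $(-1,1)\times\Sigma$ restrict to points of $K(T_\pm,k_\pm)$. The torus in $\partial Z$ obtained by capping off $T_-$ has intersection number $\pm k_-$ with $w$, so $(Y,w)$ is admissible. Theorem \ref{thm:nonvanishing} and Lemma \ref{lemma:perturbation} now apply.
\end{proof}

The next lemma takes the place of the arguments with pseudo-Anosov elements and Heegaard distance in \cite{Cla,DS1}. Recall that the center of $\Mod(\Sigma)$ is trivial for $g\geq3$, and is generated by the hyperelliptic involution $\iota$ for $g=2$.

\begin{lemma}\label{lemma:curves}
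If $\phi\in\Mod(\Sigma)$ is not central, there is a one-holed torus $T$ with $i(\partial T,\phi(\partial T))>0$.
\end{lemma}

\begin{proof}
We use standard facts about measured foliations \cite{FLP}. Every orbit of $\Mod(\Sigma)$ in the space $\mathcal{PMF}$ of projective measured foliations is dense, and $i$ is continuous and homogeneous. If there were no such $T$, it would follow that $i(\lambda,\phi(\lambda))=0$ for every measured foliation $\lambda$. When $\lambda$ is the stable foliation of a pseudo-Anosov map, it is arational and uniquely ergodic, so this equation forces $\phi(\lambda)$ to be proportional to $\lambda$. Such foliations form an invariant, hence dense, subset of $\mathcal{PMF}$. Thus $\phi$ acts trivially on $\mathcal{PMF}$. It then fixes every isotopy class of simple closed curves and commutes with all Dehn twists, so it is central.
\end{proof}

\begin{prop}\label{prop:detect}
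Let $\phi\in\widehat\Gamma$ be non-trivial, and if $g=2$ assume that it does not map to $\iota$. Then there is a non-displaceable pair $(K_-,K_+)$ with $f_\phi(K_-)\cap K_+=\emptyset$. Unless $g=2$ and $\phi\in H^1(\Sigma;\Z/n)$, we can arrange that $K_-\subset M^*$.
\end{prop}

\begin{proof}
Suppose first that the image of $\phi$ in $\Mod(\Sigma)$ is not central. Take $T$ from Lemma \ref{lemma:curves}, and put
\[
K_-=K(T,1)\subset M^*,\qquad K_+=K(\phi(T),0).
\]
This pair is non-displaceable by Proposition \ref{prop:tori}. By \eqref{eq:equivariance}, $f_\phi(K_-)=K(\phi(T),1)$, which is disjoint from $K_+$.

Otherwise $\phi$ is a non-zero class $a\in H^1(\Sigma;\Z/n)$. Choose the standard generators so that $a(\beta_g)\neq0$, and let $K_+=\{B_g=1\}$. Then $f_\phi(K_+)\cap K_+=\emptyset$, so it is enough to find a suitable $K_-$ inside $K_+$.

Write $\Sigma=\Sigma'\#T^2$, with $p\in\Sigma'$ and with $\alpha_g,\beta_g$ in the torus summand. Suppose we have an admissible pair $(Y',w)$, with $Y'$ irreducible, containing $[-1,1]\times\Sigma'$ as in Lemma \ref{lemma:perturbation}. Form the connected sum of pairs
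\[
(Y,\Sigma)=(Y',\Sigma')\,\#\,(S^1\times S^2,S^1\times\beta_g),
\]
where $\beta_g$ is identified with the equator of $S^2$. Then $I^n(Y,w)\neq0$ by Theorem \ref{thm:nonvanishing} and Lemma \ref{lemma:sum}. The complement of $(-1,1)\times\Sigma$ in $Y$ is obtained from that of $(-1,1)\times\Sigma'$ in $Y'$ by taking a boundary connected sum with a solid torus at each end. The curve $\beta_g$ bounds a meridian disk in both solid tori, so a flat connection on this complement has $B_g=1$ at both ends.

For $g=2$, take $Y'=S^1\times\Sigma'=T^3$. Let $w$ be the sum of $d\,(S^1\times\{p\})$ and a non-separating curve in a fiber outside $[-1,1]\times\Sigma'$. This pair is admissible, and Lemma \ref{lemma:perturbation} applies with $K_-=K_+$.

For $g\geq3$, take $(Y',w)$ from the proof of Proposition \ref{prop:tori}, applied to $\Sigma'$ with $k_-=1$ and any two one-holed tori $T_\pm\subset\Sigma'$ whose boundaries intersect essentially. Perform the connected sum away from $T_\pm$. Then Lemma \ref{lemma:perturbation} applies with $K_-=K_+\cap K(T_-,1)\subset M^*$.
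\end{proof}

To deal with $\iota$, and to pass from symplectic to Hamiltonian isotopies, we need some well-known information about the topology of $M^*$. Part (ii) is used in rank $2$ in \cite{DS1}.

\begin{lemma}\label{lemma:cohomology}
\textup{(i)} $H^1(M^*;\R)=0$. \textup{(ii)} If $g=2$, the triple $(g,n,d)$ is not exceptional, and $\phi\in\widehat\Gamma$ maps to $\iota$, then $f_\phi$ acts non-trivially on $H^3(M^*;\R)$.
\end{lemma}

\begin{proof}
In the exceptional case $M^*$ is the complement of the Kummer quartic in $\mathbb{CP}^3$ \cite{NR}. This surface is irreducible, so $H_1(M^*;\Z)=\Z/4$.

In the other cases, consider the smooth stack of all rank $n$ bundles with the given determinant. By Atiyah and Bott \cite{AB}, its real cohomology is freely generated by the slant products of the universal characteristic classes $c_2,\dots,c_n$ with $H_*(\Sigma)$. So $H^1=0$, and $\gamma\mapsto c_2/\gamma$ identifies $H_1(\Sigma;\R)$ with $H^3$. A bundle that is not stable has a proper subbundle of some rank $n_1$ and degree $d_1$, with quotient of rank $n_2$ and degree $d_2$, such that $n_2d_1-n_1d_2\geq0$. By Riemann--Roch, the locus of such bundles has complex codimension at least
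\[
n_1n_2(g-1)+n_2d_1-n_1d_2 .
\]
This is at least $2$ outside the exceptional case. Restriction to the stable locus, which has the same real cohomology as $M^*$, is therefore an isomorphism in degree $1$ and injective in degree $3$. This proves (i). The resulting injection $H_1(\Sigma;\R)\to H^3(M^*;\R)$ is defined by the universal $PU(n)$-bundle, and so is $\widehat\Gamma$-equivariant. Since $\iota$ acts on $H_1(\Sigma;\R)$ as $-1$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ham}]
The elements listed in the theorem act as the identity. Conversely, suppose that $f_\phi\in\Hambar(M)$ and $\phi\neq1$. By Proposition \ref{prop:detect}, $g=2$ and $\phi$ maps to $\iota$. Hamiltonian flows preserve $M^*$ and act trivially on its homology. Cycles are compact, so the uniform limit $f_\phi$ also acts trivially. By Lemma \ref{lemma:cohomology}(ii), we are in the exceptional case. Then $\phi\iota\in H^1(\Sigma;\Z/2)$ and $f_{\phi\iota}=f_\phi$, so Proposition \ref{prop:detect} gives $\phi\iota=1$.
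\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $M=M^*$ is closed and $(g,n,d)$ is not exceptional. If $\widehat\rho(\phi)$ is trivial, then $f_\phi$ is Hamiltonian by Lemma \ref{lemma:cohomology}(i). Theorem \ref{thm:ham} gives $\phi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $\psi_t$ be a symplectic isotopy of $M^*$ from the identity to $f_\phi$. By Lemma \ref{lemma:cohomology}(i) it is generated by a time-dependent Hamiltonian. Given a compact set $K_-\subset M^*$, multiply this Hamiltonian by a compactly supported function equal to $1$ near $\bigcup_t\psi_t(K_-)$. The resulting time-one map lies in $\Hambar(M)$ and agrees with $f_\phi$ on $K_-$. Thus $f_\phi(K_-)$ meets $K_+$ for every non-displaceable pair with $K_-\subset M^*$.

If $g\geq3$, Proposition \ref{prop:detect} now gives $\phi=1$. If $g=2$, it shows that $\phi$ maps to $1$ or $\iota$ in $\Mod(\Sigma)$. By Lemma \ref{lemma:cohomology}(ii) the second alternative arises only in the exceptional case, where it does occur because $f_\iota$ is the identity.
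\end{proof}

\section{Further questions}\label{sec:further}

The following is the one case in which the kernel of $\widehat\rho$ has not been determined.

\begin{problem}
Let $g=2$ and $\gcd(n,d)>1$. Is $\widehat\rho$ injective on $H^1(\Sigma;\Z/n)$?
\end{problem}

\noindent By Theorem \ref{thm:ham}, no non-zero element of this group acts by a limit of Hamiltonian flows of smooth functions on $M$. However, the set $\{B_2=1\}$ used to show this contains reducibles, so the argument says nothing about isotopies that are uncontrolled near the singular set.

In rank $2$ and genus at least $3$, Daemi and Scaduto also proved faithfulness on the monotone Fukaya category \cite[Thm.~1.2]{DS1}. We have not proved this in higher rank, since Lemma \ref{lemma:perturbation} produces intersection points but does not compute Lagrangian Floer homology.

\begin{problem}
For coprime $(n,d)$ with $n\geq3$, does $\widehat\Gamma$ act faithfully on the monotone Fukaya category of $M_g^{n,d}$?
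\end{problem}

\noindent Given Theorem \ref{thm:nonvanishing}, the input still missing from the strategy of \cite{DS1} is a $U(n)$ version of the Atiyah--Floer isomorphism of \cite{DFL}.

\begin{thebibliography}{BHPV}
\small

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem[Aur]{Aur} D. Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. 9 (2005).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bow]{Bow} J. Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).

\bibitem[CG]{CG} A. Casson and C. McA. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. 27 (1987).

\bibitem[Cla]{Cla} C. Clarkson, \emph{Three-manifold mutations detected by Heegaard Floer homology}, Algebr. Geom. Topol. 17 (2017).

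\bibitem[DFL]{DFL} A. Daemi, K. Fukaya and M. Lipyanskiy, \emph{Lagrangians, $SO(3)$-instantons and the Atiyah--Floer conjecture}, preprint (2021).

\bibitem[DIS]{DIS} A. Daemi, N. Iida and C. Scaduto, \emph{Rank three instantons, representations and sutures}, arXiv:2402.10448.

\bibitem[DS1]{DS1} A. Daemi and C. Scaduto, \emph{The mapping class group action on the odd character variety is faithful}, arXiv:2503.13350.

\bibitem[DS2]{DS2} A. Daemi and C. Scaduto, \emph{On symplectic aspects of $SU(2)$ character varieties for punctured surfaces}, arXiv:2609.28907.

\bibitem[DX]{DX} A. Daemi and Y. Xie, \emph{Sutured manifolds and polynomial invariants from higher rank bundles}, Geom. Topol. 24 (2020); arXiv:1701.00571.

\bibitem[Don1]{Don1} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).

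\bibitem[Don2]{Don2} S. K. Donaldson, \emph{Polynomial invariants for smooth four-manifolds}, Topology 29 (1990).

\bibitem[Don3]{Don3} S. K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. 53 (1999).

\bibitem[DK]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.

\bibitem[DoSm]{DoSm} S. K. Donaldson and I. Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003); arXiv:math/0012067.

\bibitem[DoSa1]{DoSa1} S. Dostoglou and D. Salamon, \emph{Instanton homology and symplectic fixed points}, in Symplectic geometry, London Math. Soc. Lecture Note Ser. 192, 1993.

\bibitem[DoSa2]{DoSa2} S. Dostoglou and D. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. 139 (1994).

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Thurston's work on surfaces}, Princeton Univ. Press, 2012.

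\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, in Lecture Notes in Math. 862, Springer, 1981.

\bibitem[Gab]{Gab} D. Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[GL]{GL} D. Gieseker and J. Li, \emph{Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. 9 (1996).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[KR]{KR} W. Kazez and R. Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).

\bibitem[Kro]{Kro} P. B. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).

\bibitem[KM1]{KM1} P. B. Kronheimer and T. S. Mrowka, \emph{Witten's conjecture and Property P}, Geom. Topol. 8 (2004).

\bibitem[KM2]{KM2} P. B. Kronheimer and T. S. Mrowka, \emph{Dehn surgery, the fundamental group and $SU(2)$}, Math. Res. Lett. 11 (2004).

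\bibitem[KM3]{KM3} P. B. Kronheimer and T. S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).

\bibitem[KM4]{KM4} P. B. Kronheimer and T. S. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011).

\bibitem[Mun]{Mun} V. Mu\~noz, \emph{Gluing formulae for Donaldson invariants for connected sums along surfaces}, Asian J. Math. 1 (1997).

\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan, \emph{Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. 89 (1969).

\bibitem[NS]{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).

\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996).

\bibitem[Ram]{Ram} S. Ramanan, \emph{The moduli spaces of vector bundles over an algebraic curve}, Math. Ann. 200 (1973).

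\bibitem[Rub]{Rub} D. Ruberman, \emph{Mutation and gauge theory I: Yang--Mills invariants}, Comment. Math. Helv. 74 (1999).

\bibitem[Smi1]{Smi1} I. Smith, \emph{Lefschetz pencils and divisors in moduli space}, Geom. Topol. 5 (2001).

\bibitem[Smi2]{Smi2} I. Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. 189 (2012).

\bibitem[Zen]{Zen} R. Zentner, \emph{Integer homology $3$-spheres admit irreducible representations in $SL(2,\C)$}, Duke Math. J. 167 (2018).

\end{thebibliography}

\end{document}
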